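# Stronger Approximation Lower Bounds for TSP with Bounded Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the (1,2)-ATSP, (1,4)-ATSP, (1,2)-TSP and (1,4)-TSP problems are NP-hard to approximate within any factor less than 85/84, 57/56, 201/200 and 126/125, respectively. For the symmetric problem with a larger constant metric bound, we obtain 93/92. The bounds 57/56 and 93/92 also exceed the best known bounds for unbounded metrics, 75/74 and 111/110. Randomized reductions give still larger constants.

## 1 Introduction

We begin with the problems and the bounds known for them.

### Traveling Salesperson (TSP) Problem

The input is a finite metric space, and the goal is a shortest tour through all of its points. The NP-hardness threshold was raised to 220/219 by Papadimitriou and Vempala [PV06], to 185/184 by Lampis [L14], to 123/122 by Karpinski, Lampis and Schmied [KLS15], and to 117/116 by Chlebík and Chlebíková [CC22]. The best bound known to us is 111/110, due to Nagda, Raghavan and Thakurta [NRT25].

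In the *(1,B)-TSP problem*, all distances lie in $\{1,\dots,B\}$. It is APX-hard already for $B=2$ [PY93]. Improving on Engebretsen and Karpinski [EK06], Karpinski and Schmied [KS12] proved the bounds 535/534 for $B=2$ and 337/336 for $B=4$. Liu, Spalding-Jamieson and Zheng [LSZ26] recently raised the first of these to 2639/2634.

### Asymmetric Traveling Salesperson (ATSP) Problem

Here the distances satisfy the triangle inequality but need not be symmetric. The best known lower bound is 75/74 [KLS15]. For the *(1,B)-ATSP problem*, the known bounds are 207/206 for $B=2$ and 141/140 for $B=4$ [KS12], and 135/134 for $B=8$ [EK06].

### Maximum Asymmetric Traveling Salesperson (MAX-ATSP) Problem

This problem asks for a heaviest tour in a complete digraph with nonnegative weights. The *MAX-(0,1)-ATSP problem* allows only the weights 0 and 1. Its known lower bound is 206/205 [KS12].

### Overview of Known Lower Bounds and Our Results

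| Problem | Previously known | Our result, if P ≠ NP | Our result, if NP ⊄ BPP |
|---|---|---|---|
| (1,2)-ATSP | 207/206 (1.00485) | **85/84** (1.01190) | 56/55 (1.01818) |
| (1,4)-ATSP | 141/140 (1.00714) | **57/56** (1.01785) | 38/37 (1.02702) |
| ATSP | 75/74 (1.01351) | **57/56** (1.01785) | 38/37 (1.02702) |
| (1,2)-TSP | 2639/2634 (1.00189) | **201/200** (1.00500) | 115/114 (1.00877) |
| (1,4)-TSP | 337/336 (1.00297) | **126/125** (1.00800) | 72/71 (1.01408) |
| TSP | 111/110 (1.00909) | **93/92** (1.01086) | 69/68 (1.01470) |

## 2 Preliminaries

Variables take values in $\{\pm1\}$. A position in an equation is called a *slot*. We write $h(p)=-p\ln p-(1-p)\ln(1-p)$.

Our counting arguments give weight $t\in(0,1)$ to a violated equation and weight 1 to a satisfied one. With $\theta=(1-t)/(1+t)$, the weight of an equation $x_1\cdots x_k=s$ is
$$\frac{1+\theta s\,x_1\cdots x_k}{1+\theta}.\tag{1}$$

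**Lemma 1.** *Let $M$ objects, of which $pM$ are marked, be assigned to $M$ slots by a uniformly random bijection. Let $\omega\in\{0,1\}^M$ indicate the marked slots. For every function $W\ge0$ and every $r>0$,*
$$\mathbb E\,W(\omega)\le (M+1)\,e^{-Mh(p)}\,r^{-pM}\sum_{\omega'\in\{0,1\}^M}r^{|\omega'|}W(\omega').$$
*Moreover, $\mathbb E\,W(\omega)$ is at most $M+1$ times the expectation of $W$ when the slots are marked independently with probability $p$.*

*Proof.* The vector $\omega$ is uniform on a set of size $\binom M{pM}\ge e^{Mh(p)}/(M+1)$. For the second claim take $r=p/(1-p)$; the cases $p\in\{0,1\}$ are trivial. ∎

## 3 Related Work

### 3.1 Hybrid Problem

The reductions of [EK06, KS12] start from the Hybrid problem of Berman and Karpinski [BK99]. This is a system of parity equations in two or three variables, obtained from Håstad's equations [H01] by replacing every variable with an amplifier graph. We use the following variant.

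**Definition 1.** A *4-Hybrid instance* $H$ consists of equalities $x=y$ and of $m$ equations $xyz=s$ on $n$ variables. Every variable occurs exactly four times, counted with multiplicity. Let $\mathrm{opt}(H)$ be the least number of violated constraints. The *incidence graph* joins variables to constraints, with one edge per occurrence. Let $\nu(H)$ be the largest number of edge-disjoint cycles in this multigraph.

We need Håstad's theorem together with a structural feature of his test, so we recall the argument.

**Theorem 1** (Håstad [H01]). *For every $\delta>0$ there are a constant $D$ and a polynomial-time reduction from SAT to systems $\mathcal E$ of equations $e:\ x_ey_ez_e=s_e$ with the following properties.*

1. *Every variable is outer or inner, and the inner variables are partitioned into blocks. The variable $x_e$ is outer, and $y_e,z_e$ are distinct variables of one block. Every outer variable and every block is involved in at most $D$ equations.*
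2. *In the yes case, some assignment violates at most $\delta|\mathcal E|$ equations.*
3. *In the no case, every map $f$ from the variables to $[-1,1]$ satisfies*
$$\Big|\sum_e s_ef(x_e)f(y_e)f(z_e)\Big|\le\delta|\mathcal E|.$$

*Proof.* We may take $\delta<1/2$ rational. By [ALM+98, R98, F98], for every $\gamma>0$ it is NP-hard to distinguish satisfiable Label Cover instances from those of value at most $\gamma$. The instances are bipartite graphs of constant degree, with a constant label set $[R]$ and a projection $\pi:[R]\to[R]$ from $w$ to $u$ on each edge $uw$.

Introduce tables $A_u,B_w,C_w$ indexed by $\{\pm1\}^R$. Make them odd by using one variable for each pair of opposite indices. The variables of $A_u$ are outer, and those of $B_w$ and $C_w$ form a block. For each edge, write down the equations
$$A_u(a)\,B_w(g)\,C_w\big(g\cdot(a\circ\pi)\cdot\zeta\big)=1$$
with multiplicities proportional to their probabilities. Here $a$ and $g$ are uniform, and each coordinate of $\zeta$ equals $-1$ independently with probability $\delta$. Property 1 is immediate, and the long codes of a satisfying labeling give property 2.

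For odd tables with values in $[-1,1]$, the mean of the left side is
$$\mathbb E_{uw}\sum_\beta \hat A_u(\pi_2\beta)\hat B_w(\beta)\hat C_w(\beta)(1-2\delta)^{|\beta|},$$
where $\pi_2\beta$ is the set of labels with an odd number of preimages in $\beta$. By Cauchy–Schwarz and $(1-2\delta)^{2|\beta|}\le 1/(4\delta|\beta|)$, the square of this mean is at most
$$\frac1{4\delta}\,\mathbb E_{uw}\sum_{\beta\ne\emptyset}\hat A_u(\pi_2\beta)^2\hat B_w(\beta)^2/|\beta|.$$
Let every vertex draw a set with probability equal to its squared Fourier coefficient, and take a random element of it as its label. This shows that the last expectation is at most $\gamma$. Choose $\gamma=4\delta^3$. ∎

### 3.2 Approximation Hardness of TSP Problems

Several of our tools come from earlier work. Parity graphs with two traversals are used in [EK06, KS12], and we claim no novelty for those in Sections 6 and 7. The gadgets of Section 8 are built from forced edges, as in [L14, KLS15]. In particular, the cycle there corresponds to the pair of parallel forced edges in [KLS15]. Consistency graphs weaker than full expanders appear in [BK99, PV06].

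Random wiring as a way to bound occurrences is due to Trevisan [T01]. First-moment estimates for cuts of random regular graphs go back to Bollobás [B88]. The function $F$ of Section 5.4 is the Bethe free energy of the Ising model (cf. [DM10]).

Our contribution has two parts. We analyze the consistency graphs jointly with the three-variable equations, inside blocks of constant size. We then realize the resulting instances with no vertices spent on equalities, and few or none on the other equations.

## 4 Our Contribution

**Theorem 2.** *Let $\varepsilon>0$.*

*(i) Given a 4-Hybrid instance with $n=9m/2$ and $\nu(H)\le\varepsilon m$, it is NP-hard to distinguish $\mathrm{opt}(H)\le\varepsilon m$ from $\mathrm{opt}(H)\ge0.36\,m$.*

*(ii) Given a 4-Hybrid instance with $n=12m/7$ and $\nu(H)\le\varepsilon m$, it is NP-hard under randomized reductions to distinguish $\mathrm{opt}(H)\le\varepsilon m$ from $\mathrm{opt}(H)\ge0.242\,m$.*

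**Theorem 3.** *Consider one of the following problems and its associated number $\kappa$.*

| (1,2)-ATSP | (1,4)-ATSP | (1,2)-TSP | (1,4)-TSP | (1,B)-TSP, $B\ge4$ even |
|---|---|---|---|---|
| $6n+3m$ | $4n+2m$ | $16n$ | $10n$ | $6n+6m$ |

*From a 4-Hybrid instance $H$, one can construct in polynomial time an instance of the problem and a number $S>0$ such that the optimal tour length $L$ satisfies*

*(a) $L/S\le\kappa+O(\mathrm{opt}(H)+\nu(H)+1)$,*

*(b) $L/S\ge\kappa+\mathrm{opt}(H)-\nu(H)$.*

*In the last column, a further term $O(1+(n+m)/B)$ is subtracted in (b). All implied constants are absolute.*

**Corollary 1.** *It is NP-hard to approximate the (1,2)-ATSP, (1,4)-ATSP, (1,2)-TSP and (1,4)-TSP problems within any factor less than 85/84, 57/56, 201/200 and 126/125, respectively. For some constant $B$, the same holds for the (1,B)-TSP problem and 93/92. Under randomized reductions, the five bounds become 56/55, 38/37, 115/114, 72/71 and 69/68.*

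*Proof.* We may assume $m\ge1/\varepsilon$. In Theorem 2(i), the five values of $\kappa/m$ are $30,20,72,45,33$. As $\varepsilon\to0$, and $B\to\infty$ in the last case, the gap tends to $1+0.36\,m/\kappa$. In Theorem 2(ii), the values of $7\kappa/m$ are $93,62,192,120,114$, and the gap tends to $1+0.242\,m/\kappa$. These limits are at least the stated bounds. In the last case they are strictly larger, so a fixed $B$ suffices. ∎

**Corollary 2.** *It is NP-hard to approximate the MAX-(0,1)-ATSP problem within any factor less than 84/83, and the TSP problem in shortest-path metrics of unweighted graphs within any factor less than 201/200.*

*Proof.* Our (1,2)-ATSP instances have exactly $\kappa S$ vertices. Replacing each distance $d$ by the weight $2-d$ therefore gives a gap tending to $1/(1-0.012)>84/83$. For the second claim, add a universal vertex to the graph of 1-edges of a (1,2)-TSP instance. This changes the optimum by $O(1)$. ∎

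## 5 Approximation Hardness of the 4-Hybrid Problem

### 5.1 Main Ideas

An amplifier guarantees that an inconsistent assignment never helps, however its occurrences are wired to the equations. This is more than we need. Under a random wiring, there are too few cheap inconsistent assignments for any of them to repair many equations.

In Theorem 1, two of the three variables of every equation lie in one block of constant size. A good wiring for them can thus be found by exhaustive search. Only the outer variables need an amplifier, and a weakened one suffices.

### 5.2 Constructing $H$ from $\mathcal E$

Take $\mathcal E$ from Theorem 1 and discard unused variables. Let $N$ be a large even constant. Replace each equation by $N$ copies, so that $m=N|\mathcal E|$.

A variable that occurs $d$ times in $\mathcal E$ now has $M=Nd$ slots. We replace it by a *cloud*, which consists of new variables, equalities between them, and $M$ spare occurrences called *contacts*. The contacts are assigned to the $M$ slots by a random bijection.

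- An **inner cloud** has $M$ variables with one contact each. Their other $3M$ occurrences are assigned by a random bijection to the slots of $3M/2$ equalities. These equalities form a random cubic multigraph.
- An **outer cloud** has a *ring* of $3M/2$ variables, joined cyclically by equalities, and $M$ *hubs*. Every hub has one contact and occurs in three equalities. The other $3M$ slots of these equalities are filled, by a random bijection, with the two remaining occurrences of each ring variable.

All bijections are uniform and independent. Every variable occurs four times, and $n=(2+\frac52)m=9m/2$.

A *piece* is the collection of random choices made for one outer variable, or for all variables of one block. It is *good* if it satisfies the conclusion of Lemma 2 or Lemma 4, respectively.

### 5.3 Outer Clouds

Given an assignment to an outer cloud, let $\sigma$ be a majority value on the ring. Let $p\le1/2$ be the fraction of ring variables with value $-\sigma$. Let $J$ be the number of hubs with value $-\sigma$, and $V$ the number of violated equalities.

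**Lemma 2.** *For large $N$, with probability at least $1/2$, every assignment satisfies*
$$V\ge J-0.0015M\ \text{ if }p\le1/3,\qquad V\ge0.38M\ \text{ if }p>1/3.$$

*Proof.* Let $T$ be the set of ring variables with value $-\sigma$. Consider a hub with $j$ of its three equalities leading to $T$. It contributes at least $\min(j,2-j)$ to $V-J$ and at least $\min(j,3-j)$ to $V$.

Define $X(T)$ as the number of violated ring equalities plus the sum of these minima. We use the first minimum if $p\le1/3$ and the second otherwise. It suffices to bound $X(T)$ from below.

Put $t=1/10$. The generating polynomial of a hub in the two cases is
$$P(r)=1+3tr+3r^2+r^3/t,\qquad\text{respectively}\qquad P(r)=1+3tr+3tr^2+r^3.$$
For $\lambda>0$, the transfer matrix $\left(\begin{smallmatrix}1&t\sqrt\lambda\\ t\sqrt\lambda&\lambda\end{smallmatrix}\right)$ has largest eigenvalue
$$\Lambda=\tfrac12\Big(1+\lambda+\sqrt{(1-\lambda)^2+4t^2\lambda}\Big).$$
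Hence the total weight of the ring equalities, summed over all $T$ of density $p$, is at most $2(\Lambda\lambda^{-p})^{3M/2}$. Applying Lemma 1 to the $3M$ hub slots gives
$$\mathbb E\sum_{T\text{ of density }p}t^{X(T)}\le2(3M+1)\,e^{M(\alpha+\beta p-3h(p))},$$
where $\alpha=\frac32\ln\Lambda+\ln P(r)$ and $\beta=-\frac32\ln\lambda-3\ln r$.

The function $\alpha+\beta p-3h(p)$ is convex, so on an interval it suffices to check the endpoints. The last four columns below are upper bounds. The last row uses the second polynomial.

| Range of $p$ | $\lambda$ | $r$ | $\alpha$ | $\beta$ | Left endpoint | Right endpoint |
|---|---|---|---|---|---|---|
| $[0,\,0.004]$ | 0.1 | 0.005 | 0.00324 | 19.35 | 0.00324 | 0.0025 |
| $[0.004,\,0.07]$ | 0.5 | 0.05 | 0.0382 | 10.03 | 0.0001 | −0.02 |
| $[0.07,\,1/3]$ | 0.9 | 0.25 | 0.434 | 4.32 | −0.02 | −0.03 |
| $[1/3,\,1/2]$ | 1 | 0.8 | 0.808 | 0.67 | −0.878 | −0.93 |

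There are $O(M)$ values of $p$. By Markov's inequality, with probability at least $1/2$, every $T$ satisfies $X(T)\ln10\ge-0.00324M-O(\log M)$ in the first case and $X(T)\ln10\ge0.878M-O(\log M)$ in the second. Finally, $0.00324/\ln10<0.0015$ and $0.878/\ln 10>0.38$. ∎

### 5.4 Inner Clouds

For $b\in[-1,1]$ and $p=(1-b)/2$, define
$$F(b)=-2h(p)+\inf_{r>0}\Big[\tfrac32\ln(1+2tr+r^2)-3p\ln r\Big].$$
This function is even and continuous, and $F(0)=\ln2-\frac32\ln(1+\theta)$. For $\theta>1/2$, put
$$\Delta(\theta)=\frac12\ln\frac{4\theta^3}{3\theta-1}.$$

**Lemma 3.** *For the equalities of a random cubic multigraph on $k$ variables, the expected total weight of the assignments with mean $b$ is at most $(3k+1)e^{kF(b)}$. If $\theta>1/2$, then $F(b)\le F(0)+\Delta(\theta)$. If $\theta=5/7$, then also $F(b)\le F(0)+0.17b^2$.*

*Proof.* There are at most $e^{kh(p)}$ such assignments. Lemma 1, applied to the $3k$ slots, gives the first claim.

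Let $0\le b<1$, and write the minimizer as $r=(1-\mu)/(1+\mu)$ with $0\le\mu<1$. The stationarity condition is
$$b=\frac{(1+\theta)\mu}{1+\theta\mu^2},\qquad\text{that is,}\qquad \operatorname{artanh}b=\operatorname{artanh}\mu+\operatorname{artanh}(\theta\mu).$$
Thus $b$ increases with $\mu$, and
$$F'(b)=2\operatorname{artanh}b-3\operatorname{artanh}\mu=2\operatorname{artanh}(\theta\mu)-\operatorname{artanh}\mu .$$
For $\mu>0$, this has the sign of $2\theta-1-\theta^2\mu^2$. So the maximum is attained at $\theta^2\mu^2=2\theta-1$.

At that point $p/(1-p)=r^{3/2}$ and $\sqrt r=(1-\theta\mu)/(1+\theta\mu)$. Consequently,
$$F=\tfrac32\ln(1+2tr+r^2)-2\ln(1+r^{3/2}).$$
Substituting
$$1+2tr+r^2=\frac{4(1+\theta\mu^2)}{(1+\theta)(1+\mu)^2},\quad 1+r^{3/2}=\frac{2(1+3\theta^2\mu^2)}{(1+\theta\mu)^3},\quad 1+\mu=\frac{(1+\theta\mu)^2}{2\theta}$$
gives $F=F(0)+\Delta(\theta)$.

For $\theta=5/7$, all terms of $F'(b)=\sum_{j\text{ odd}}(2\theta^j-1)\mu^j/j$ after the first are negative. Since $\mu=b(7+5\mu^2)/12$,
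$$F'(b)\le\tfrac37\mu-0.09\mu^3=\frac b{12}\big(\tfrac37-0.09\mu^2\big)(7+5\mu^2).$$
The product of the two brackets increases on $0\le\mu\le1$. Hence $F'(b)\le(\frac37-0.09)b\le0.34b$, and we integrate. ∎

In the rest of this subsection, $t=1/6$ and $\theta=5/7$. Then $F(0)=-0.115347\ldots$ and $\Delta=\frac12\ln\frac{125}{98}=0.121673\ldots$

Fix a block and let $\mathcal E'$ be its set of equations. Consider an assignment $A$ to its clouds, with mean $b(y)$ on the cloud of $y$, and a vector $\sigma\in\{-1,0,1\}^{\mathcal E'}$. Let $V(\sigma,A)$ count

- the violated equalities in these clouds, and
- the copies of equations $e$ with $\sigma_e\ne0$ that are violated when the outer slot is given the value $\sigma_e$.

Put $\xi_e=\theta s_e\sigma_e\,b(y_e)b(z_e)$, and set $\rho(\pm1)=0.3616$ and $\rho(0)=-0.0071$.

**Lemma 4.** *For large $N$, with probability at least $1/2$, all $\sigma$ and $A$ satisfy*
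$$V(\sigma,A)\ge N\sum_{e\in\mathcal E'}\Big(\rho(\sigma_e)-\frac{\xi_e+\xi_e^3/3}{\ln6}\Big).$$

*Proof.* Fix $\sigma$ and the means $b$. There are $N^{O(1)}$ such choices, with constants depending on $D$. For a fixed $A$, the cubic graphs and the contact bijections are independent. Apply Lemma 3 to the former, and (1) and the second part of Lemma 1 to the latter. This gives
$$\mathbb E\sum_{A\text{ with means }b}t^{V(\sigma,A)}\le N^{O(1)}\exp\Big(N\sum_e\Phi_e\Big),$$
where
$$\Phi_e=F(b(y_e))+F(b(z_e))+|\sigma_e|\ln\frac{1+\xi_e}{1+\theta}.$$

If $\sigma_e=0$, then $\Phi_e\le2(F(0)+\Delta)<0.00707\ln6$.

For $\sigma_e\ne0$, we first show that all $b,b'\in[-1,1]$ satisfy
$$F(b)+F(b')-\tfrac12\theta^2b^2b'^2\le2F(0)+\Delta.\tag2$$
Write $\max(F(b)-F(0),0)=\Delta u$, and define $u'$ likewise. By Lemma 3, $u,u'\in[0,1]$ and $b^2b'^2\ge\Delta^2uu'/0.17^2$. Since $\theta^2\Delta>2\cdot0.17^2$, the left side of (2) is at most $2F(0)+\Delta(u+u'-uu')$. This proves (2).

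Now use $\ln(1+\xi)\le\xi-\xi^2/2+\xi^3/3$, which holds for $\xi>-1$. Together with (2), it yields
$$\Phi_e\le2F(0)+\Delta-\ln(1+\theta)+\xi_e+\xi_e^3/3<-0.36165\ln6+\xi_e+\xi_e^3/3 .$$
Markov's inequality and a union bound over $(\sigma,b)$ lose an additive $O(\log N)$ in the bound on $V$. The slack in the constants absorbs this loss. ∎

### 5.5 Proof of Theorem 2(i)

Choose $\delta\le\min(\varepsilon,10^{-4})$. In the yes case, give each cloud the value of its variable. This shows $\mathrm{opt}(H)\le\varepsilon m$ for every wiring.

**The no case.** Suppose all pieces are good, and fix an assignment to $H$. For an outer variable $x$, let $\sigma(x)$ be the majority value of its ring if $p\le1/3$, and let $\sigma(x)=0$ otherwise. Put $\sigma_e=\sigma(x_e)$.

A copy counted in $V(\sigma,A)$ is either violated or contains a hub counted in $J$. So the number of violated constraints is at least the sum of

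- $V(\sigma,A)$ over all blocks,
- $V-J$ over the outer clouds with $\sigma(x)\neq0$, and
- $V$ over the remaining outer clouds.

Apply property 3 of Theorem 1 to the map equal to $\sigma$ on outer variables and $b$ on inner variables. Apply it again with $b^3$ in place of $b$. This gives
$$\Big|\sum_e\xi_e\Big|\le\delta|\mathcal E|,\qquad\Big|\sum_e\xi_e^3\Big|\le\delta|\mathcal E|.$$
By Lemmas 2 and 4, the number of violated constraints is at least
$$m\cdot\min(0.3616-0.0015,\ 0.38-0.0071)-\delta m\ge0.36\,m .$$

**Few cycles.** Fix $g\ge36/\varepsilon$, and call a cycle of the incidence graph *short* if its length is at most $g$. Implied constants here depend on $g$ and $D$, but not on $N$. For large $N$, no ring is short.

Explore the ball of radius $g$ around a given vertex, revealing values of the bijections as needed. Only $O(1)$ values are revealed. A cycle can appear only if a revealed edge ends within distance $g$, along non-random edges, of a vertex already seen. Every bijection acts on $\Omega(N)$ elements. So the vertex lies on a short cycle with probability $O(1/N)$.

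By property 1 of Theorem 1, this event depends on only $O(1)$ pieces. The pieces are independent, and each is good with probability at least $1/2$. After conditioning every piece on being good, the probability is therefore still $O(1/N)$. Hence the number $Y$ of vertices on short cycles has conditional expectation $O(m/N)$.

**Derandomization.** Pieces have constant size and finitely many isomorphism types, so their good outcomes can be listed. The variable $Y$ is a sum of indicators, each depending on $O(1)$ pieces. The method of conditional expectations thus finds, in polynomial time, good outcomes for all pieces with $Y=O(m/N)$.

The incidence graph has $4n$ edges and maximum degree four. Therefore $\nu(H)\le2Y+4n/g\le\varepsilon m$ for large $N$. ∎

### 5.6 Proof of Theorem 2(ii)

Let $14\mid N$, and use the following cloud for every variable, inner or outer. Take a random cubic multigraph on $k=M/7$ variables and subdivide each edge twice. Each cubic variable gets one contact, and each subdividing variable gets two. The cloud has $4k$ variables and $7k$ contacts, so $n=12m/7$.

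The yes case is unchanged. The exploration argument and Markov's inequality give $\nu(H)\le\varepsilon m$ with probability at least $0.9$ for large $N$.

Consider the no case, and put $t=1/9$ and $\theta=4/5$. Sum the weight of a subdivided edge with ends $x,x'$ over its two middle variables. The result is $4(1+\theta^3xx')/(1+\theta)^3$. By Lemma 3 with parameter $\theta^3>1/2$, the expected total weight of all assignments to one cloud is at most
$$N^{O(1)}\exp\Big(k\big(4\ln2-\tfrac92\ln(1+\theta)+\Delta(\theta^3)\big)\Big).$$

Now fix an assignment, and let $f(v)$ be the mean value of the contacts of $v$. By Lemma 1, (1) and property 3 of Theorem 1, the expected weight of the three-variable equations is at most
$$e^{O(m\log N/N)}\prod_e\Big(\frac{1+\theta s_ef(x_e)f(y_e)f(z_e)}{1+\theta}\Big)^N\le e^{O(m\log N/N)+\delta m}(1+\theta)^{-m}.$$
The values $k$ sum to $3m/7$, and
$$\tfrac37\big(4\ln2-\tfrac92\ln1.8+\Delta(0.512)\big)-\ln1.8<-0.5327 .$$
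For small $\delta$ and large $N$, the expected total weight of all assignments to $H$ is thus at most $e^{-0.532m}$. Since $0.242\ln9<0.5318$, Markov's inequality gives $\mathrm{opt}(H)\ge0.242\,m$ with probability $1-e^{-\Omega(m)}$. ∎

## 6 Approximation Hardness of the (1,2)-ATSP and (1,4)-ATSP Problems

### 6.1 Main Ideas

All five reductions have the same form. Fix an integer $U$. We build a graph or digraph from disjoint *gadgets*, whose edges have length 1, and from *connections* of length $U$.

A gadget has *legs*, each attached to a vertex called a *terminal*. Every leg belongs to one constraint, and connections join only legs of the same constraint. A *state* of a gadget is a walk through all its vertices, together with two *active* legs at the ends of the walk. All states of a gadget have the same length, which we write as $c-U$.

Distances are shortest-path distances truncated at $2U$. They define a $(1,2U)$ instance. A *jump* is a step of length $2U$ between two arbitrary vertices. The optimum $L$ equals the least length of a closed walk that visits all vertices and may use jumps.

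### 6.2 Constructing the Instance from $H$

We label the four occurrences of each variable bijectively by $\{\mathrm{in},\mathrm{out}\}\times\{+,-\}$. An occurrence is *active* if its sign equals the value of the variable.

**Lemma 5.** *Prescribe a parity for every constraint. In polynomial time one can find a labeling such that*

1. *every constraint contains both an in-occurrence and an out-occurrence, and*
2. *all but at most $\nu(H)$ constraints are equivalent to the condition that their number of active occurrences has the prescribed parity.*

*Proof.* Orient the incidence graph so that in-degree and out-degree differ by at most one at each vertex. This defines the directions and gives the first property.

Split every variable vertex into two vertices of degree two, one with the in-edges and one with the out-edges. We need edge signs whose product is $-1$ at each split vertex. At each constraint, the second property also prescribes the product of the signs.

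In each component, choose a spanning tree rooted at a constraint and fix the signs from the leaves upward. This meets every requirement except possibly the one at the root. Each component has minimum degree at least two, so its edges contain a cycle of the incidence graph. Hence there are at most $\nu(H)$ components. ∎

Let $H'$ be the system of these parity conditions. Then $|\mathrm{opt}(H')-\mathrm{opt}(H)|\le\nu(H)$. In this section, we prescribe even parity for equalities and odd parity for three-variable equations. We take $U\in\{1,2\}$.

**Parity graphs.** The gadget is the bidirected path $v_1\leftrightarrow v_2\leftrightarrow v_3$.

- State $+$ is $v_1\to v_2\to v_3$. It enters by leg $(\mathrm{in},+)$ at $v_1$ and leaves by leg $(\mathrm{out},+)$ at $v_3$.
- State $-$ is the reverse path. It enters by $(\mathrm{in},-)$ at $v_3$ and leaves by $(\mathrm{out},-)$ at $v_1$.

Thus $c=2+U$.

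**Copies.** Choose a prime $K$ with $3m<K\le6m$. Take copies $H_i$ and $\bar H_i$ of $H'$ for $i\in\mathbb Z_K$, with in and out exchanged in the copies $\bar H_i$. Each variable of each copy gets a parity graph, whose legs represent its occurrences.

**Helpers.** Give the three-variable equations $e$ distinct shifts $\tau(e)\in\mathbb Z_K$. For every $e$ and $i$, add one more parity graph, called a *helper*. Its legs $(\mathrm{out},+)$ and $(\mathrm{in},-)$ belong to $e$ in $H_i$. Its legs $(\mathrm{in},+)$ and $(\mathrm{out},-)$ belong to $e$ in $\bar H_{i+\tau(e)}$. In either state, it contributes exactly one active leg to each of the two equations.

**Connections.** Within every constraint, draw a connection from each out-leg to each in-leg.

Put $S=KU$. There are $K(2n+m)$ gadgets, so the sum of their values $c$ is $\kappa S$.

### 6.3 Constructing a Tour from an Assignment

Use an optimal assignment for $H'$ in every copy, and traverse the variable gadgets in the corresponding states. In a satisfied equality, connect the two legs if they are active.

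A satisfied three-variable equation has one or three active occurrences. If it has three, both directions are present, and we connect an out-leg to an in-leg. One active leg remains. We connect it to the helper, which determines the helper's state. In the copies $\bar H_i$ we use the reversed connections, and these require the same helper states.

At violated constraints we use no connections, and their helpers get arbitrary states. We obtain a family of walks that covers all vertices and has total length at most $\kappa S$. The walks are of three kinds.

1. *Open walks.* They end at violated constraints, so there are $O(K\,\mathrm{opt}(H'))$ of them.
2. *Closed walks that avoid helpers.* Within one copy, they correspond to edge-disjoint closed trails of the incidence graph. So there are at most $2K\nu(H)$ of them.
3. *Closed walks through helpers.* Consider a segment of $H_i$ between the helpers of $e$ and $e'$. We have $e\ne e'$, since each equation uses one helper leg. The walk continues along the reversed segment in $\bar H_{i+\tau(e')}$, and then along the original segment in $H_{i+\tau(e')-\tau(e)}$. Since $K$ is prime, all $2K$ copies of the segment form a single closed walk. So there are at most $K$ walks of this kind.

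Joining the walks costs one jump each. This proves Theorem 3(a).

### 6.4 Constructing an Assignment from a Tour

Let $W$ be a closed walk through all vertices. Deleting its connections and jumps splits it into *visits* to the gadgets. Suppose a gadget receives $k$ visits of total length $w$. Let $z$ record, modulo 2, how often each of its legs is used.

We say that the gadget is *rigid in $W$ with error $\eta$* if the following two conditions hold.

- **(R1)** $w+kU\ge c-\eta$.
- **(R2)** If no visit starts or ends with a jump, and $z$ is not the indicator of the active legs of a state, then $w+kU\ge c+U-\eta$.

The next lemma also applies to the constructions of Sections 7 and 8.

**Lemma 6.** *Suppose that the instance contains $C$ copies of $H'$ and that every gadget is rigid in $W$ with error $\eta$. Then $W$ has length at least*
$$\sum_{\text{gadgets}}(c-\eta)+\frac U2\,C\,\mathrm{opt}(H').$$

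*Proof.* Charge half of every connection and jump to each of its ends. A gadget with $\ell$ jump ends is charged $w+kU+\ell U/2$.

Give the gadget a state whose active legs are closest to $z$, and let $d$ be the Hamming distance. Each of our gadgets has either four legs and two complementary states, or two legs and one state. Hence $d\le2$. Moreover, $d\equiv|z|\equiv\ell\pmod 2$.

If $\ell\ge1$, then $d\le\ell$, and we use (R1). If $\ell=0$, then $d\in\{0,2\}$, and we use (R1) or (R2). In all cases the charge is at least $c-\eta+dU/2$.

The chosen states define an assignment in each copy. Every connection has two ends, so $z$ has even sum over the legs of any constraint. Suppose that $z$ agrees with the chosen states on all these legs. Then the number of active legs is even. Helpers, where present, contribute an odd number of them. So the constraint of $H'$ is satisfied.

Every violated constraint therefore owns a leg counted by some $d$. It follows that $\sum d\ge C\,\mathrm{opt}(H')$. ∎

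### 6.5 Proof of Theorem 3 for the Asymmetric Problems

It remains to verify rigidity with $\eta=0$. If $k$ walks cover a gadget with $q$ vertices, then $w\ge q-k$. Hence
$$w+kU\ge q+(U-1)k\ge q+U-1.\tag3$$
The right side equals $c$, which proves (R1).

For (R2), all visits start and end at terminals. If equality holds throughout (3), the visits are vertex-disjoint paths. Then $v_2$ is an interior vertex of a path, and this path is a state. Otherwise $w+kU\ge c+1$, which suffices for $U=1$.

For $U=2$, every walk between terminals has even length, and $c$ is even. Hence $w+kU\ge c+2$.

Lemma 6 with $C=2K$ now gives Theorem 3(b). ∎

## 7 Approximation Hardness of the (1,2)-TSP and (1,4)-TSP Problems

### 7.1 Constructing the Instance from $H$

Prescribe even parity for all constraints in Lemma 5, and ignore the directions. We use one copy of $H'$ and no helpers. The legs of each constraint are joined pairwise by connections.

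The parity graph is a ladder with rails $a_1a_2a_3$ and $b_1b_2b_3$ and rungs $a_jb_j$ for $j=1,2,3$. For $U=1$, the first and third rungs are subdivided once. For $U=2$, all three rungs are subdivided once.

The two $+$ legs are at $a_1,b_3$, and the two $-$ legs are at $b_1,a_3$. With the subdividing vertices omitted, the states are the Hamiltonian paths
$$a_1b_1b_2a_2a_3b_3\qquad\text{and}\qquad b_1a_1a_2b_2b_3a_3 .$$
Thus $c=8$ for $U=1$ and $c=10$ for $U=2$. With $S=U/2$, we have $nc=\kappa S$.

### 7.2 Proof of Theorem 3 for $B=2$ and $B=4$

(a) A satisfied constraint has zero or two active legs. In the latter case we connect them. As in Section 6.3, we get $O(\mathrm{opt}(H'))$ open walks and at most $\nu(H)$ closed walks. We join them by jumps.

(b) Inequality (3) again gives (R1) with $\eta=0$. For (R2), suppose that equality holds in (3). Then the ladder is covered by vertex-disjoint paths whose ends are terminals, so every other vertex has degree two in these paths.

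In particular, all subdivided rungs are used. If the middle rung were unused, all four rail edges would be used, closing a cycle. So the middle rung is used, and each of $a_2,b_2$ uses exactly one rail edge. If these two edges lead to the same outer rung, they close a cycle. Otherwise we have one of the two states.

Every other family of visits has $w+kU\ge c+1$. For $U=2$, the ladder is bipartite with all terminals in one class, so this improves to $c+2$. Apply Lemma 6 with $C=1$. ∎

## 8 Approximation Hardness of the (1,B)-TSP Problem for Large $B$

### 8.1 Constructing the Instance from $H$

Let $U=B/2\ge2$. Prescribe parities as in Section 6, ignore the directions, and take the same $2K$ copies $H_i,\bar H_i$.

**Variables.** The gadget is a cycle of $2U$ edges with two antipodal terminals. One terminal carries both $+$ legs and the other carries both $-$ legs. A state goes once around the cycle from the corresponding terminal, so $c=3U$. The two legs of an equality are joined by a connection.

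**Helpers.** Give the $3m$ slots $j$ of the three-variable equations distinct shifts $\tau(j)\in\mathbb Z_K$. For every $j$ and $i$, add a path of $U$ edges with one leg at each end. One leg belongs to the equation of $j$ in $H_i$, and the other to the same equation in $\bar H_{i+\tau(j)}$. The only state traverses the path, so $c=2U$.

Each three-variable equation now has three helper legs. We join them pairwise by connections. We also join each of them to the variable leg in its slot. Note that every variable leg has exactly one connection.

With $S=KU$, the sum of all values $c$ is $6KUn+6KUm=\kappa S$.

### 8.2 Proof of Theorem 3 for the $(1,B)$-TSP Problem

(a) In a satisfied three-variable equation, connect each active variable leg to its helper leg. Zero or two helper legs remain. In the latter case, connect them to each other. Equalities and violated constraints are treated as before.

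The count of Section 6.3 applies with slots in place of equations. Every segment between helpers ends at two different slots, so its $2K$ copies form one closed walk. There are at most $3m<K$ such segments.

(b) View an optimal closed walk as a connected Eulerian multigraph. As long as some connection is used at least twice, delete two of its copies. After $j$ deletions we have saved $2Uj$, all degrees are even, and there are at most $j+1$ components. Reconnect them by a cycle of at most $j+1$ jumps. This gives a closed walk $W$ of length at most $L+2U$ that uses every connection at most once.

We claim that all gadgets are rigid in $W$ with error 2. Inequality (3) gives (R1). It also gives (R2) when $k\ge2$, since then $w+kU$ is at least $4U-2$ for a cycle and at least $3U-1$ for a helper. It remains to check (R2) for $k=1$.

For a helper, the visit must start and end at the same terminal. Thus $w\ge2U$, and $w+U\ge c+U$.

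For a cycle, the visit uses two distinct legs, because each leg is used at most once. These legs do not form a state, so the visit runs between the two antipodal terminals. The edges of one half of the cycle then have odd multiplicity. The edges of the other half have even multiplicity, and at most one of them is unused. Hence $w\ge U+2(U-1)$, and $w+U\ge c+U-2$.

There are $K(2n+3m)$ gadgets. Lemma 6 with $C=2K$ yields
$$L/S\ge\kappa+\mathrm{opt}(H')-\frac{4n+6m}{U}-\frac2K .$$
This completes the proof of Theorem 3. ∎

## 9 Further Research

We do not know how to derandomize Theorem 2(ii), whose union bound ranges over assignments to the whole instance. Doing so would turn the last column of the overview table into NP-hardness results. More generally, any better gap for the 4-Hybrid problem carries over to the TSP problems through Theorem 3. Our clouds were chosen for ease of verification, and we do not expect them to be optimal.
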